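\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\liea}{\mathfrak{a}}
\newcommand{\lieb}{\mathfrak{b}}
\newcommand{\lieg}{\mathfrak{g}}
\newcommand{\liek}{\mathfrak{k}}
\newcommand{\liem}{\mathfrak{m}}
\newcommand{\liet}{\mathfrak{t}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\WF}{\operatorname{WF}}

\newtheorem{Theorem}{Theorem}[section]
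\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Def}[Theorem]{Definition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title{Local rigidity of the Riemannian symmetric spaces of compact type\\ by finitely many lengths of closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a Riemannian symmetric space of compact type, of any rank. We show that finitely many lengths of closed geodesics determine the metric of $M$ among all nearby Riemannian metrics if and only if no round sphere is a direct factor of $M$. Thus the flexibility discovered by Zoll on the sphere occurs on no irreducible space of higher rank.

The result follows from a sharp inequality. If $M$ has no sphere factor, there are finitely many congruence classes of closed geodesics with the following property: every small non-isometric change of the metric which preserves the volume produces from them both a strictly shorter and a strictly longer closed geodesic. The inequality comes with a H\"older stability estimate. Moreover, the only nearby metrics for which these classes survive as families of closed geodesics are the symmetric ones.
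\end{abstract}

\noindent\textbf{MS classification numbers.} 53C35 (Primary); 53C22, 53C24, 53C65

\section{Introduction}

The totally geodesic submanifolds of a Riemannian symmetric space come in large families of mutually congruent ones. For the irreducible spaces of rank 2 these families were determined by \textsc{Klein}, in a series of papers which ends with \cite{Kl}. For the exceptional spaces, the maximal totally geodesic submanifolds were found by \textsc{Kollross} and \textsc{Rodr\'iguez-V\'azquez} \cite{KRV}. The present article is concerned with the inverse question: \emph{do the totally geodesic submanifolds determine the metric?} We will see that near the symmetric metric very little of this information is needed. It suffices to know the lengths of the closed geodesics which arise from finitely many congruence classes.

There is one classical obstruction. The round metric of $\Sph^p$, $p\ge2$, can be deformed non-trivially through Zoll metrics, all of whose geodesics are closed and have the same length (\cite{Be}, Chapter~4). We say that $M$ has a \emph{sphere factor} if it is globally isometric to a product $\Sph^p\times M'$ with $p\ge 2$, where $M'$ may be a point. For a metric $g$ we denote by $\cL(g)$ the set of lengths of its closed geodesics. Iterates are included, and neither multiplicities nor a marking are recorded.

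\begin{Theorem}\label{T:main}
For a Riemannian symmetric space $(M,g_0)$ of compact type the following are equivalent.
\begin{enumerate}
\item[(a)] $M$ has no sphere factor.
\item[(b)] There exist $L,\varepsilon>0$ and $k\in\mathbb N$ such that every smooth metric $g$ on $M$ with
\[ \|g-g_0\|_{C^k}<\varepsilon \qquad\text{and}\qquad \cL(g)\cap(0,L]\subset\cL(g_0) \]
is isometric to $g_0$.
\item[(c)] Every metric $g$ in some $C^\infty$-neighbourhood of $g_0$ with $\cL(g)=\cL(g_0)$ is isometric to $g_0$.
\end{enumerate}
\end{Theorem}

Condition (a) holds for every irreducible space of rank $\ge2$, in particular for all the spaces whose submanifolds are classified in \cite{Kl}.

We deduce Theorem~\ref{T:main} from a sharp inequality. When the metric is perturbed, a congruence class of closed geodesics of length $\ell_j$ generally breaks up. Let $\ell_j^-(g)$ and $\ell_j^+(g)$ be the least and the greatest length of the closed $g$-geodesics which arise from it. Theorem~\ref{T:ineq} states that under condition (a) there are finitely many classes such that for all $g$ near $g_0$
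\begin{equation}\label{eq:intro}
\min_j\frac{\ell_j^-(g)}{\ell_j}\;\le\;\left(\frac{\vol(g)}{\vol(g_0)}\right)^{1/\dim M}\le\;\max_j\frac{\ell_j^+(g)}{\ell_j}\;.
\end{equation}
Equality on either side holds only if $g$ is isometric to a multiple of $g_0$, and either deficit bounds the distance of $g$ from these metrics.

The earlier results of this kind concern rank 1. The Zoll rigidity of the projective spaces was proved to first order by \textsc{Michel} \cite{Mi} and \textsc{Tsukamoto} \cite{Ts}, and locally by \textsc{Kiyohara} \cite{Ki}; for $\R\mathrm P^n$ see also \cite{Be}, Appendix~D. In rank 1, inequalities of the type \eqref{eq:intro} belong to the local systolic theory of Zoll contact forms, see \textsc{\'Alvarez Paiva} and \textsc{Balacheff} \cite{APB} and \textsc{Abbondandolo} and \textsc{Benedetti} \cite{AB}. That theory depends on the periodicity of the geodesic flow. In higher rank the flow is not periodic, and finitely many classes of closed geodesics fill only a subset of positive codimension of the unit tangent bundle.

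In higher rank, the X-ray transform of functions was treated by \textsc{Helgason} \cite{He2} and by \textsc{Klein}, \textsc{Thorbergsson} and \textsc{Verh\'oczki} \cite{KTV}. \textsc{Gasqui} and \textsc{Goldschmidt} \cite{GG} proved infinitesimal rigidity for complex quadrics and Grassmannians; their hypothesis involves all closed geodesics, and their conclusion is of first order. \textsc{Molina} and \textsc{Olmos} \cite{MO} obtained local symmetry from the hypothesis that every geodesic lies in a compact flat of dimension $\ge2$. I know of no earlier local rigidity theorem for the length spectrum of an irreducible space of compact type and rank $\ge2$.

The linearization of our problem is the integration of symmetric 2-tensors over closed geodesics. The proof has three steps.
\begin{enumerate}
\item[(1)] Finitely many congruence classes detect all singularities of a divergence-free tensor. This is the main new point. Conjugate points can cancel singularities, and on the sphere they do. We show that a coprimality condition in the unit lattice excludes the cancellation, and that this condition can be met when there is no sphere factor.
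\item[(2)] Step (1) leaves a finite-dimensional kernel, which is removed by adding finitely many classes. This requires infinitesimal rigidity in the sense of \cite{GG}. That statement is only a tool here, but as I know no published reference covering all spaces, a proof is included. It reduces the question to totally geodesic submanifolds which are locally the product of a flat and a space of rank 1. As in \cite{Kl}, it is their global isometry type that matters.
\item[(3)] The resulting linear estimate loses derivatives. The loss is absorbed by interpolation against a quadratic remainder. This device, and its use for volume inequalities, are taken from \textsc{Croke}, \textsc{Dairbekov} and \textsc{Sharafutdinov} \cite{CDS} and from \textsc{Guillarmou} and \textsc{Lefeuvre} \cite{GL}.
\end{enumerate}

Section~\ref{Se:general} collects facts on the unit lattice and on the perturbation of closed geodesics. Sections~\ref{Se:reg}, \ref{Se:kernel} and \ref{Se:rigid} carry out the three steps, and Section~\ref{Se:summary} summarizes the outcome.

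\section{General facts on closed geodesics in symmetric spaces}\label{Se:general}

\subsection{Roots and the unit lattice}

Throughout, $(M,g_0)$ is a symmetric space of compact type, of dimension $n$ and rank $r$. It need not be irreducible or simply connected. We write $M=G/K$, where $G$ is the universal cover of the transvection group, and we let $o$ be the origin. Let $\sigma$ be the involution and $\lieg=\liek\oplus\liem$ its eigenspace decomposition. We identify $\liem$ with $T_oM$ and with $T_o^*M$. The metric is induced by an inner product on $\lieg$ which is invariant under $G$ and $\sigma$.

We fix a Cartan subalgebra (maximal flat subspace) $\liea\subset\liem$. As in \cite{Kl}, Section~2, we have the root system $\Delta\subset\liea^*$, the Weyl group $W$, the root spaces $\liem_\alpha$ and the vectors $\alpha^\sharp\in\liea$ dual to the roots. If $\xi=\xi_\liea+\sum_{\alpha>0}\xi_\alpha$ is the root space decomposition of $\xi\in\liem$, there are mutually orthogonal $\zeta_\alpha\in\liek$ with $|\zeta_\alpha|=|\xi_\alpha|$ and
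\begin{equation}\label{eq:Ad}
\Ad(\exp H)\xi=\xi_\liea+\sum_{\alpha>0}\bigl(\cos\alpha(H)\,\xi_\alpha+\sin\alpha(H)\,\zeta_\alpha\bigr)\qquad(H\in\liea).
\end{equation}
The irreducible factors $\liem^i$ of $\liem$ correspond to the irreducible components of $\Delta$, and we put $\liea^i:=\liea\cap\liem^i$.

The group $K$ lies between its identity component $K_0$ and $K^*:=\{a\in G\mid \Ad(a)\sigma=\sigma\Ad(a)\}$. The \emph{unit lattice} $\Gamma:=\{Z\in\liea\mid\exp Z\in K\}$ is $W$-invariant. It lies between the unit lattices of $G/K_0$ and $G/K^*$, which are
\[ \Gamma_0=\operatorname{span}_\Z\{2\pi\alpha^\sharp/|\alpha|^2\mid\alpha\in\Delta\}\qquad\text{and}\qquad\Gamma^*=\{Z\in\liea\mid\alpha(Z)\in\pi\Z\text{ for all }\alpha\in\Delta\}, \]
see \cite{He1}, Chapter~VII, \S\S8--9. Every element of $\pi_1(M)=K/K_0$ is represented by a geodesic loop, and therefore $K=K_0\exp(\Gamma)$. For each root $\alpha$, the group $\alpha(\Gamma)$ is either $\pi\Z$ or $2\pi\Z$.

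\begin{Def}
A root $\alpha$ is \emph{spherical} if $\alpha/2\notin\Delta$ and $\alpha(\Gamma)=2\pi\Z$.
\end{Def}

\begin{Prop}\label{P:spherical}
\begin{enumerate}
\item[(a)] If $\alpha$ is spherical, then $M=M^1\times M'$, where $M^1$ is simply connected and irreducible with a root system of type $C_p$, $p\ge1$, and $\alpha$ is a long root of $M^1$.
\item[(b)] If $M$ has no sphere factor, then $\alpha(\Gamma)=\pi\Z$ holds for the shortest roots $\alpha$ of every irreducible component of $\Delta$.
\end{enumerate}
\end{Prop}

\begin{proof}
(a) Because $\Gamma_0\subset\Gamma$, all the Cartan integers $2\langle\alpha,\beta\rangle/|\beta|^2$, $\beta\in\Delta$, are even. By the list of irreducible root systems, an indivisible root with this property is a long root in a component of type $C_p$, where $C_1=A_1$. Let $\liea^1$ belong to this component, and let $\pm\alpha_1,\dots,\pm\alpha_p$ be its long roots. They are conjugate under $W$, hence all spherical. So the projection of $\Gamma$ to $\liea^1$ lies in $\{H\in\liea^1\mid\alpha_i(H)\in2\pi\Z\text{ for all }i\}\subset\Gamma_0$. Thus $\Gamma$ is the direct sum of $\Gamma_0\cap\liea^1$ and a lattice orthogonal to $\liea^1$, and $K=K_0\exp(\Gamma)$ splits accordingly.

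(b) If a shortest root were spherical, (a) would hold with $p=1$, and $M^1$ would be a sphere.
\end{proof}

\subsection{Perturbation of a congruence class}

For $Z\in\Gamma\setminus\{0\}$ let $\gamma_Z:\R/\Z\to M$, $t\mapsto\exp(tZ)o$, and let $\cC_Z:=\{a\gamma_Z\mid a\in G\}$ be its congruence class. Every closed geodesic belongs to one of these classes. Hence $\cL(g_0)=\{|Z|\mid Z\in\Gamma\setminus\{0\}\}$ is discrete. For a symmetric 2-tensor $h$ on $M$ we define a function on $G$ by
\[ I_Zh(a):=\int_0^1h\bigl((a\gamma_Z)'(t),(a\gamma_Z)'(t)\bigr)\,dt\;. \]
The operator $I_Z$ is $G$-equivariant, is bounded from $C^j$ to $C^j$ for all $j$, and extends continuously to distributions.

Let $E_g(\gamma):=\int_0^1g(\gamma',\gamma')\,dt$ be the energy on the Hilbert manifold of $H^1$-loops. The next proposition is the usual Lyapunov--Schmidt reduction, compare \cite{We}. The non-degeneracy on which it rests is due to \textsc{Ziller} \cite{Zi}.

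\begin{Prop}\label{P:reduction}
There is a neighbourhood $\mathcal U_Z$ of $\cC_Z$ in the loop space with the following property. For every smooth metric $g$ which is sufficiently $C^2$-close to $g_0$ there is a smooth function $e_g$ on $\cC_Z$ whose critical points correspond bijectively to the closed $g$-geodesics in $\mathcal U_Z$, the critical values being their squared lengths. These geodesics have distance $O(\|g-g_0\|_{C^1})$ from $\cC_Z$. Uniformly for all $G$-invariant metrics $g_1$ near $g_0$ we have
\begin{equation}\label{eq:expansion}
e_g(a\gamma_Z)=g_1(Z,Z)+I_Z(g-g_1)(a)+O\bigl(\|g-g_1\|_{C^1}^2\bigr)\;.
\end{equation}
\end{Prop}

\begin{proof}
In the parallel frame given by $\exp(tZ)$, the Jacobi equation along $\gamma_Z$ reads $y''=\ad(Z)^2y$. Its bounded solutions are the $\liem$-components of $\Ad(\exp(-tZ))Y$ with $Y\in\lieg$, that is, the restrictions of Killing fields. So every periodic Jacobi field is tangent to $\cC_Z$. The Hessian of $E_{g_0}$ is a self-adjoint Fredholm operator, and it is therefore invertible on the normal spaces of the compact manifold $\cC_Z$.

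Let $\mathcal U_Z$ be a thin tubular neighbourhood. On it we have $\|E_g-E_{g_1}\|_{C^j}\le C\|g-g_1\|_{C^j}$ for $j\le2$. By the implicit function theorem, $E_g$ has exactly one critical point $\nu_g(\gamma)$ on the normal disc at $\gamma\in\cC_Z$, and this point depends smoothly on $\gamma$. Put $e_g:=E_g\circ\nu_g$. Then $\nu_g(\gamma)$ is critical for $E_g$ if and only if $\gamma$ is critical for $e_g$.

An invariant metric $g_1$ has the same geodesics as $g_0$. Hence the differential of $E_g$ at $\gamma$ is $O(\|g-g_1\|_{C^1})$, and so is the distance from $\gamma$ to $\nu_g(\gamma)$. Taylor's formula gives $e_g(\gamma)=E_g(\gamma)+O(\|g-g_1\|_{C^1}^2)$, which is \eqref{eq:expansion}.
\end{proof}

\begin{Def}
We put $\ell_Z^-(g):=\sqrt{\min e_g}$ and $\ell_Z^+(g):=\sqrt{\max e_g}$. These are the least and the greatest length of a closed $g$-geodesic in $\mathcal U_Z$. We say that $\cC_Z$ \emph{persists} for $g$ if $\ell_Z^-(g)=\ell_Z^+(g)$, or equivalently, if all the loops $\nu_g(\gamma)$ are $g$-geodesics.
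\end{Def}

By the distance estimate in Proposition~\ref{P:reduction}, $\ell_Z^\pm(g)$ does not change if $g$ is pulled back by a diffeomorphism which is $C^3$-close to the identity.

\section{Regularity from finitely many congruence classes}\label{Se:reg}

In this section we suppose that $M$ has no sphere factor. Divergences are always taken with respect to $g_0$.

\begin{Theorem}\label{T:reg}
There is a finite set $\cZ\subset\Gamma\setminus\{0\}$ with the following property. If $h$ is a distributional symmetric 2-tensor on $M$ with $\dv h=0$, and $I_Zh$ is smooth for all $Z\in\cZ$, then $h$ is smooth.
\end{Theorem}

\begin{Remark}
The microlocal treatment of Radon transforms goes back to \textsc{Guillemin} and \textsc{Sternberg} \cite{GS}. For restricted families of geodesics see \cite{GU}, and for tensors with incomplete data see \cite{SU}. The following definition is the form which the Bolker condition of that theory takes in our situation.
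\end{Remark}

\subsection{Admissible vectors}

\begin{Def}
Let $\xi\in\liem\setminus\{0\}$. A vector $v=\Ad(k)Z$ with $k\in K$ and $Z\in\Gamma$ is \emph{admissible} for $\xi$ if
\[ \langle v,\xi\rangle=0\qquad\text{and}\qquad\{t\in\R\mid\Ad(\exp tv)\xi\in\liem\}=\Z\;. \]
\end{Def}

Put $\xi':=\Ad(k)^{-1}\xi$. By \eqref{eq:Ad}, the second condition says:
\begin{equation}\label{eq:coprime}
\text{the integers $\alpha(Z)/\pi$, for the roots $\alpha$ with $\xi'_\alpha\ne0$, have greatest common divisor $1$.}
\end{equation}
For fixed $Z$ this is an open condition on $\xi'$, and it implies $[v,\xi]\ne0$.

\begin{Prop}\label{P:admissible}
Let $\xi\in\liem\setminus\{0\}$. A quadratic form $q$ which vanishes on all vectors admissible for $\xi$ vanishes on $\xi^\perp$.
\end{Prop}

\begin{proof}
Let $\liem^\xi$ be the sum of those irreducible factors of $\liem$ in which $\xi$ has a non-zero component. It is spanned by the orbit $\Ad(K_0)\xi$. Let $\Delta^\xi$ be its root system, with simple roots $\beta_1,\dots,\beta_p$.

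\textbf{The case $p\ge2$.} Let $\Gamma'$ be the set of $Z\in\Gamma$ for which $\phi(Z):=\frac1\pi(\beta_1(Z),\dots,\beta_p(Z))$ is a primitive vector of $\Z^p$. We first show that $\R_+\Gamma'$ is dense in $\liea$.

The homomorphism $\phi:\Gamma\to\Z^p$ has rank $p$. By Proposition~\ref{P:spherical}(b), its image is not contained in $d\,\Z^p$ for any $d\ge2$. So in suitable bases it has the Smith normal form
\[ \phi(z_1,\dots,z_r)=(z_1,d_2z_2,\dots,d_pz_p),\qquad d_i\ne0\;. \]
Let $H\in\liea$ have first coordinate $\pm1$, and let $P>|d_2|$ be a prime. At a bounded distance from $PH$ there is a lattice point $Z$ with $z_1=\pm P$ and $P\nmid z_2$. Then $Z\in\Gamma'$, and $Z/P\to H$ as $P\to\infty$. This proves the density.

Next we choose $k_0\in K_0$ such that $\xi':=\Ad(k_0)^{-1}\xi$ satisfies $\xi'_\alpha\ne0$ for all $\alpha\in\Delta^\xi$, and $\xi'_\liea\notin\R\alpha^\sharp$ for all $\alpha\in\Delta$. This is possible: as $p\ge2$, we only exclude finitely many proper linear subspaces of $\liem^\xi$, and the orbit is a connected analytic manifold spanning $\liem^\xi$. By the second property there is a regular $H_0\in\liea$ orthogonal to $\xi'$.

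At $(k_0,H_0)$ the map $(k,H)\mapsto\Ad(k)H$ is a submersion. The function $\rho(k,H):=\langle\Ad(k)H,\xi\rangle$ has a non-zero derivative in $k$ there, because $[H_0,\xi']\ne0$. Every $v\in\xi^\perp$ near $\Ad(k_0)H_0$ has the form $\Ad(k)H$ with $(k,H)$ near $(k_0,H_0)$ and $\rho(k,H)=0$. Choose $H_i\in\R_+\Gamma'$ with $H_i\to H$. The implicit function theorem gives $k_i\to k$ with $\rho(k_i,H_i)=0$. By \eqref{eq:coprime}, $\Ad(k_i)H_i$ is a multiple of an admissible vector for large $i$. Hence $q(v)=0$. So $q$ vanishes on an open subset of $\xi^\perp$, and therefore on $\xi^\perp$.

\textbf{The case $p=1$.} Put $\alpha:=\beta_1$. Let $v\in\xi^\perp$ have a non-zero component $v^1$ in $\liem^\xi$, and choose $k\in K_0$ with $v\in\Ad(k)\liea$. Then $\Ad(k)\liea$ meets $\liem^\xi$ in $\R v^1$, so it is orthogonal to $\xi$.

The $\liem_\alpha$-component of $\Ad(k)^{-1}\xi$ vanishes only if the plane spanned by $v^1$ and $\xi$ has curvature $4|\alpha|^2$. This means that $v^1$ lies in the $2\alpha$-root space of $\liem^\xi$ with respect to $\R\xi$, which is a proper subspace of $\xi^\perp\cap\liem^\xi$. So for a dense set of $v$ that component is non-zero, and then every vector $\Ad(k)Z$ with $Z\in\Gamma$ and $\alpha(Z)=\pi$ is admissible. By Proposition~\ref{P:spherical}(b) such $Z$ exist, and they are Zariski dense in the affine hyperplane $\{\alpha=\pi\}$ of $\liea$. As $q$ is homogeneous, it vanishes on $\Ad(k)\liea$. Hence $q(v)=0$ for a dense set of $v\in\xi^\perp$.
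\end{proof}

\subsection{Proof of Theorem~\ref{T:reg}}

Fix $\xi\in\liem\setminus\{0\}$ and a vector $v=\Ad(k_0)Z$ which is admissible for $\xi$. Let $x\mapsto a_x$ be a smooth section of $G\to M$ over a normal coordinate chart $\Omega$ around $o$, with $a_o=1$. Let $w\ge0$ be a smooth function on $K$ with $w(k_0)>0$ and with small support. For $\chi\in C^\infty(\R/\Z)$ we put
\[ \Psi(x,k,t):=a_xk\exp(tZ)o,\qquad N_\chi h(x):=\int_K\int_0^1h(\partial_t\Psi,\partial_t\Psi)\,w(k)\,\chi(t)\,dt\,dk\;. \]
For $\chi=1$ we have $N_1h(x)=\int_Kw(k)\,I_Zh(a_xk)\,dk$. Thus $N_1h$ is smooth if $I_Zh$ is smooth.

\paragraph{Distant points do not contribute.}
The map $\Psi:\Omega\times K\times\R/\Z\to M$ is a submersion, because the elements $a_xk$ fill an open subset of $G$. The operator $N_\chi$ is a pull-back by $\Psi$, followed by a smooth contraction and an integration over the compact fibre. Let $(x,\eta)\in\WF(N_\chi h)$. By the rules for wave front sets (\cite{Ho}, Section~8.2) there are $k\in\operatorname{supp}w$, $t\in\operatorname{supp}\chi$ and a covector $\vartheta\in\WF(h)$ at $y:=\Psi(x,k,t)$ with $d\Psi^*\vartheta=(\eta,0,0)$.

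We apply this equation to the variation $\exp(sY)a_xk$ of $a_xk$, where $Y\in\lieg$. It gives $\vartheta(Y^*_y)=\eta(Y^*_x)$ for the Killing field $Y^*$ of $Y$. Write $\eta=(a_xk)_*\eta'$ and $\vartheta=(a_xk\exp tZ)_*\vartheta'$ with $\eta',\vartheta'\in\liem$. Since $Y$ is arbitrary, we obtain
\[ \Ad(\exp tZ)\vartheta'=\eta',\qquad\text{in particular}\qquad\Ad(\exp(-tZ))\eta'\in\liem\;. \]
If $(x,\eta)$ lies in a small conic neighbourhood $\mathcal V$ of $(o,\xi)$ and the support of $w$ is small, then $\eta'$ satisfies \eqref{eq:coprime}. Therefore $t=0$ in $\R/\Z$, and $(y,\vartheta)=(x,\eta)$. We have shown:
\begin{equation}\label{eq:WF}
\WF(N_\chi h)\cap\mathcal V\subset\WF(h),\qquad\text{and}\qquad\WF(N_\chi h)\cap\mathcal V=\varnothing\ \text{ if }0\notin\operatorname{supp}\chi\;.
\end{equation}

\paragraph{The symbol.}
Now let $\chi$ be equal to $1$ near $0$ and have small support. Let $\varphi\in C_c^\infty(\Omega)$ be equal to $1$ near $o$. Let $\psi$ be a classical symbol of order $0$ on $\R^n$ which is supported in a narrow cone around $\xi$ and equals $1$ at all large points of a smaller such cone. By \eqref{eq:WF}, $N_1h$ agrees with $N_\chi\psi(D)(\varphi h)$ microlocally on a conic neighbourhood of $(o,\xi)$ which does not depend on $h$. For $x$ near $o$ we have
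\begin{align*}
N_\chi\psi(D)(\varphi h)(x)&=(2\pi)^{-n}\int e^{ix\cdot\eta}\,\psi(\eta)\,b(x,\eta)\,\widehat{\varphi h}(\eta)\,d\eta\;,\\
b(x,\eta)\,q&:=\iint e^{i(\Psi(x,k,t)-x)\cdot\eta}\,q(\partial_t\Psi,\partial_t\Psi)\,w(k)\,\chi(t)\,dt\,dk\;,
\end{align*}
where $q$ denotes a constant symmetric bilinear form.

Write $\Psi-x=t\,\Theta(x,k,t)$ and $\eta=\lambda\omega$ with $|\omega|=1$. Then $\Theta(o,k,0)=\Ad(k)Z$. The function $k\mapsto\langle\Ad(k)Z,\xi\rangle$ vanishes at $k_0$, and its derivative there is non-zero because $[v,\xi]\ne0$. So we can use $s:=\Theta\cdot\omega$ as one of the coordinates on $K$ near $k_0$, with smooth dependence on $(x,t,\omega)$. Integrating over the other coordinates we get
\[ b(x,\lambda\omega)=\iint e^{i\lambda st}B(x,\omega,s,t)\,ds\,dt\;, \]
where $B$ is smooth and compactly supported in $(s,t)$. By stationary phase, $\psi b$ is a classical symbol of order $-1$ with leading term $2\pi\lambda^{-1}\psi\,B(x,\omega,0,0)$.

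Hence $N_1$ is, microlocally near $(o,\xi)$, a pseudodifferential operator. Its principal symbol at $(o,\xi)$ is $q\mapsto\int q(v',v')\,dm(v')$, where $m$ is a non-zero positive measure carried by $\Ad(\operatorname{supp}w)Z$. After division by the mass of $m$, this functional tends to $q\mapsto q(v,v)$ as the support of $w$ shrinks to $k_0$.

\paragraph{Ellipticity.}
By Proposition~\ref{P:admissible} there are finitely many vectors $v_i=\Ad(k_i)Z_i$, admissible for $\xi$, such that the linear map
\[ q\mapsto\bigl(q(\xi,\cdot\,),\,(q(v_i,v_i))_i\bigr) \]
is injective. Up to a constant, $q\mapsto q(\xi,\cdot\,)$ is the symbol of $\dv$. If the weights $w$ have small enough supports, the system formed by $\dv$ and the operators $N_1$ belonging to the $v_i$ therefore has an injective principal symbol on a conic neighbourhood $\mathcal V_\xi$ of $(o,\xi)$. (We equalize the orders by composing $\dv$ with an elliptic operator of order $-2$.) By microlocal elliptic regularity, $\WF(h)\cap\mathcal V_\xi=\varnothing$ whenever $\dv h=0$ and all $I_{Z_i}h$ are smooth.

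Finitely many of the $\mathcal V_\xi$ cover $T_o^*M\setminus\{0\}$. Let $\cZ$ consist of the corresponding $Z_i$. A tensor $h$ as in the theorem is then smooth near $o$. The hypotheses on $h$ are $G$-invariant, so $h$ is smooth everywhere. \hfill$\Box$

\section{The kernel of the linearized problem}\label{Se:kernel}

This section supplies the auxiliary statement needed for step (2).

\begin{Prop}\label{P:kernel}
Suppose that $M$ has no sphere factor. If $h$ is a smooth symmetric 2-tensor with $\dv h=0$ and $I_Zh=0$ for all $Z\in\Gamma\setminus\{0\}$, then $h=0$.
\end{Prop}

\begin{Remark}
For projective spaces, complex quadrics and Grassmannians see \cite{Mi}, \cite{Ts}, \cite{GG}; compare also \cite{EG}. Restriction to totally geodesic submanifolds is the basic technique of \cite{GG}. The module $\cK$ below corresponds to the Killing tensors of $M$. These are studied by invariant theory also in the preprint \cite{KT}, whose results we do not use.
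\end{Remark}

\subsection{Equivariant polynomial maps}

Let $V$ be a finite-dimensional complex representation of $G$. We denote by $\cF$ the space of $K$-equivariant polynomial maps $F:\liem\to V$, and we extend these maps to $\liem_\C$. The space $\cF$ is a graded module over the algebra $R$ of $K$-invariant polynomials. We consider the $R$-linear operator
\[ X:\cF\to\cF,\quad(XF)(x):=x\cdot F(x),\qquad\text{and}\qquad\cK:=\ker X\;. \]
Let $V=\bigoplus V_\mu$, where $H\in\liea$ acts on $V_\mu$ by $i\mu(H)$. We write $F_\mu:\liea\to V_\mu$ for the components of $F|\liea$, and we consider the condition
\begin{equation}\label{eq:Z}
F_\mu\text{ vanishes on }\ker\mu\text{ for every }\mu\quad(\text{in particular }F_0=0).
\end{equation}

\begin{Prop}\label{P:division}
Suppose that $M$ has no sphere factor. Every $F\in\cF$ of degree $\le2$ which satisfies \eqref{eq:Z} belongs to $X\cF$.
\end{Prop}

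\begin{proof}[Deduction of Proposition~\ref{P:kernel}]
We may suppose that $h$ is complex-valued and lies in a single isotypic component. Then $h(a_*x,a_*x)=\sum_i\lambda_i(aF^i(x))$ for $a\in G$ and $x\in\liem$. Here $V$ is irreducible, $(\lambda_i)$ is a basis of $V^*$, and the $F^i\in\cF$ are homogeneous of degree $2$.

The values of $F^i$ on $\liea$ are fixed by $\exp(\Gamma)$, so only weights with $\mu(\Gamma)\subset2\pi\Z$ occur in them. As $V$ is irreducible, $I_Zh=0$ means that
\[ 0=\int_0^1\exp(tZ)F^i(Z)\,dt=\sum_{\mu(Z)=0}F^i_\mu(Z) \]
for all $i$. For the weights which occur, $\Gamma\cap\ker\mu$ is Zariski dense in $\ker\mu$. Hence each $F^i$ satisfies \eqref{eq:Z}, and so $F^i=XU^i$ with $U^i\in\cF$ linear. The operator $X$ corresponds to differentiation along geodesics. Thus $h$ is the symmetrized covariant derivative of the 1-form $a_*x\mapsto\sum_i\lambda_i(aU^i(x))$. Since $\dv h=0$, integration by parts gives $h=0$.
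\end{proof}

The rest of the section proves Proposition~\ref{P:division}. Sphere factors are allowed until the last paragraph.

Let $\bG$ and $\bK$ be the complexifications of $G$ and $K^*$. For $x\in\lieg_\C$, we denote its centralizers by $\bG_x$ and $\lieg_x\subset\lieg_\C$. An element of $\liem_\C$ is \emph{regular} if its centralizer in $\liem_\C$ has dimension $r$. We use the following results of \textsc{Kostant} and \textsc{Rallis} \cite{KR}; see also \cite{GPR}, Sections~2 and~4.
\begin{enumerate}
\item[(K1)] The elements of $R$ are $\bK$-invariant, and restriction to $\liea$ identifies $R$ with the polynomial algebra $\C[\liea]^W$. The algebra $\C[\liem]$ is free over $R$. We denote by $\Pi:\liem_\C\to\C^r$ the map given by basic invariants.
\item[(K2)] In each fibre of $\Pi$ the regular elements form one dense $\bK$-orbit, of codimension $r$ in $\liem_\C$. The dimension of $\lieg_x$ is the same for all regular $x$. The non-regular elements have codimension $\ge2$.
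\item[(K3)] There is a $\sigma$-invariant semisimple subalgebra $\tilde\lieg\subset\lieg_\C$ with Cartan subalgebra $\liea_\C$, whose root system is that of the indivisible roots of $\Delta$. It contains a principal $\mathfrak{sl}_2$-triple $(e,z,f)$ with $e,f\in\liem_\C$, $z\in\liek_\C$ and $e+f\in\liea_\C$. The slice $S:=e+(\lieg_f\cap\liem_\C)$ equals $e+(\lieg_f\cap\tilde\lieg)$ and consists of regular elements, and $\Pi|S$ is an isomorphism.
\end{enumerate}
The neutral element $z$ is conjugate to $e+f$, which acts by $2$ on the root spaces of a system of simple restricted roots. So $e$ is an even nilpotent element of $\lieg_\C$, and $\bG_z$ is conjugate to the centralizer $\bL$ of $\liea$, which is connected. For even $e$, a theorem of \textsc{McGovern} (\cite{McG}, Theorem~3.1 and Corollary~3.2) states that $\C[\bG/\bG_e]$ and $\C[\bG/\bG_z]$ are isomorphic $\bG$-modules. Therefore
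\begin{equation}\label{eq:McG}
\dim V^{\bG_e}=\dim V^{\bL}=:n_0\;.
\end{equation}

Let $\mathbf C\subset\bG$ be the centralizer of the triple. Then $\bG_e$ is the product of $\mathbf C$ and a connected unipotent group. We claim that
\begin{equation}\label{eq:C}
\mathbf C\subset\bK\;.
\end{equation}
Indeed, any $c\in\mathbf C$ fixes $e+f$, so it lies in $\bL$. Thus $c=ma$, where $m\in\bK$ is fixed by $\sigma$ and $a\in\exp(\liea_\C)$. As $\mathbf C$ is $\sigma$-invariant, $a^2=\sigma(c)^{-1}c$ lies in $\mathbf C$. The span of the triple contains a sum of non-zero root vectors, one for each simple root, and $a^2$ fixes it. Hence $\Ad(a^2)=1$, which means $a\in\bK$.

\begin{Prop}\label{P:Killing}
Every vector of $V^{\bG_e}$ is the value at $e$ of an element of $\cK$. The $R$-module $X\cF$ is free.
\end{Prop}

\begin{proof}
By \eqref{eq:C}, $\mathbf C$ preserves $S$ and $\Pi$, so it fixes $S$ pointwise. For $x\in S$ put $E_x:=\{v\in V^{\mathbf C}\mid\lieg_xv=0\}$. By (K2), these spaces are the kernels of a morphism of vector bundles over $S$. We have $E_e=V^{\bG_e}$. A generic $x\in S$ is conjugate to a regular element of $\liea_\C$. For such $x$ the group $\bG_x$ is conjugate to $\bL$ and contains $\mathbf C$, so that $E_x=V^{\bG_x}$. By \eqref{eq:McG}, the morphism has its generic rank at $e$. Hence every $v\in V^{\bG_e}$ is the value at $e$ of a polynomial map $u:S\to V$ with $u(x)\in E_x$ for all $x$.

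By (K2) and (K3), the action map $\bK\times S\to\liem_\C$ is a submersion onto the regular set. The preimage of $S$ is $\{(k,x)\mid\Ad(k)x=x\}$. It is mapped submersively to $S$, so the pairs with generic $x$ are dense in it. For these pairs $ku(x)=u(x)$ holds, and by continuity it holds for all pairs in the preimage. Therefore $U(\Ad(k)x):=ku(x)$ defines an equivariant holomorphic map on the regular set, with $x\cdot U(x)=0$. It extends to $\liem_\C$, because the complement has codimension $\ge2$. The homogeneous terms of its Taylor series lie in $\cK$, and $v$ is in the span of their values at $e$. This proves the first statement.

In particular there are homogeneous $U_1,\dots,U_{n_0}\in\cK$ whose values at $e$ are linearly independent. The module $\cF$ is free, being a graded direct summand of $\C[\liem]\otimes V$. Homogeneous invariants of positive degree vanish at $e$. So by the graded Nakayama lemma the $U_i$ are part of a basis of $\cF$.

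Let $U\in\cK$. For generic $H\in\liea$, the vector $U(H)$ is annihilated by $\liea$ and by the centralizer of $\liea$ in $\liek$, so it lies in $V^\bL$. Thus $U(x)$ is a linear combination of the $U_i(x)$ for generic $x\in\liem$. With respect to a $G$-invariant Hermitian product, the functions $\langle U_i,U_j\rangle$ and $\langle U,U_j\rangle$ on $\liem$ belong to $R$. By Cramer's rule, a multiple of $U$ by a non-zero element of $R$ lies in $\sum RU_i$. As the $U_i$ are part of a basis, $U$ itself lies there. Hence $\cK=\sum RU_i$, and $X\cF\cong\cF/\cK$ is free.
\end{proof}

\begin{Prop}\label{P:denominator}
Let $F\in\cF$ with $F_0=0$.
\begin{enumerate}
\item[(a)] The ideal $\{q\in R\mid qF\in X\cF\}$ has a single generator $q_F$, and $q_F|\liea$ is a (possibly empty) product of non-zero weights of $V$.
\item[(b)] Let $s\in\liea$, and let $\liem_s$ be its centralizer in $\liem$. If the equation $x\cdot U(x)=F(x)$ has a smooth solution $U$ on a neighbourhood of $s$ in $\liem_s$, then $q_F(s)\ne0$.
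\end{enumerate}
\end{Prop}

\begin{proof}
(a) The characteristic polynomial of $x\in\liem$ on $V$ has the form $t^{\dim V_0}p_x(t)$, with coefficients in $R$. Because $F_0=0$, we have $p_x(x)F(x)=0$ on $\liea$, and hence on $\liem$. So $p\in R$, defined by $p(x):=p_x(0)$, lies in the ideal. On $\liea$ it is a constant times the product of the non-zero weights. Let $c_i$ be the coordinates of $pF$ in a basis of $X\cF$. Then $qF\in X\cF$ holds if and only if $p$ divides all $qc_i$. As $R$ is factorial, the ideal is generated by a divisor of $p$.

(b) Let $Y$ run through a complement of the centralizer of $s$ in $\liek$, and let $y\in\liem_s$. Then $(Y,y)\mapsto\Ad(\exp Y)y$ is a local diffeomorphism at $(0,s)$. So $U(\Ad(\exp Y)y):=\exp(Y)U(y)$ extends the solution to a neighbourhood of $s$ in $\liem$. Its Taylor series at $s$ is a formal solution. The completion of a Noetherian local ring is faithfully flat, so there are a polynomial $q$ with $q(s)\ne0$ and a polynomial map $U'$ with $q(x)F(x)=x\cdot U'(x)$. We multiply this equation by $\bar q$ and average over $K$. The average of $|q|^2$ then lies in the ideal, and it is positive at $s$.
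\end{proof}

\subsection{The projective spaces}

\begin{Prop}\label{P:rank1}
Suppose $r=1$ and $K=K^*$. Then every $F\in\cF$ with $F_0=0$ belongs to $X\cF$.
\end{Prop}

\begin{proof}
Here $R=\C[Q]$ with $Q(x)=\langle x,x\rangle$, so we may take $q_F=Q^j$. Assume $j\ge1$, and write $Q^jF=XU$. Then $e\cdot U(e)=0$. By equivariance and \eqref{eq:C}, the vector $U(e)$ is fixed by $\mathbf C$ and annihilated by $\lieg_e\cap\liek_\C$. Since $\lieg_e\cap\liem_\C=\C e$, it follows that $U(e)\in V^{\bG_e}$.

By Proposition~\ref{P:Killing} we can subtract an element of $\cK$ from $U$ and arrange $U(e)=0$. By (K2), $U$ then vanishes on the cone $\{Q=0\}$. As $\dim\liem\ge2$, the polynomial $Q$ is square-free, so it divides $U$. Thus $Q^{j-1}F\in X\cF$, a contradiction.
\end{proof}

\subsection{Totally geodesic submanifolds of maximal rank}

We call a point $s$ of a hyperplane $\lieb\subset\liea$ \emph{generic} if every root and every weight of $V$ which vanishes at $s$ vanishes on $\lieb$. We use the same term for points of $\lieb_\C$.

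\begin{Prop}\label{P:walls}
If $F\in\cF$ satisfies \eqref{eq:Z}, then $q_F|\liea$ is, up to a constant, a product of spherical roots. In particular $F\in X\cF$ if there are no spherical roots.
\end{Prop}

\begin{proof}
Let $\lieb$ be the kernel of a non-zero weight, but not the kernel of a spherical root, and let $s\in\lieb$ be generic. By Proposition~\ref{P:denominator} it suffices to solve $x\cdot U(x)=F(x)$ near $s$ in $\liem_s$. If $\lieb$ is not the kernel of any root, then $\liem_s=\liea$. In this case $U:=\sum_{\mu\ne0}F_\mu/(i\mu)$ is a solution, and it is polynomial by \eqref{eq:Z}.

Otherwise $\lieb=\ker\alpha$ for an indivisible root $\alpha$ with $\alpha(\Gamma)=\pi\Z$. Then $\liem_s$ is the Lie triple system
\[ \liem_s=\lieb\oplus\liem',\qquad\liem':=\R\alpha^\sharp\oplus\liem_\alpha\oplus\liem_{2\alpha}\;. \]
Let $B$ be the torus $\exp(\lieb)$, and let $K_s$ be the centralizer of $\lieb$ in $K$. Let $G'$ be the simply connected group with Lie algebra $[\liem',\liem']\oplus\liem'$, and let $K'\subset G'$ be the preimage of $K_sB$. Then $G'/K'$ is a symmetric space of compact type and rank $1$. It is the quotient by $B$ of the totally geodesic submanifold tangent to $\liem_s$. Its unit lattice is the projection of $\Gamma$ to $\R\alpha^\sharp$. Since $\alpha(\Gamma)=\pi\Z$, we have $K'=K'^*$.

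Write $V=V'\oplus V''$, where $V'$ is the subspace annihilated by $\lieb$ and $V''$ is the sum of the other weight spaces. The elements of $\liem_s$ preserve both summands. Those near $s$ are invertible on $V''$, so the $V''$-component of the equation is solvable.

On $V'$, the element $b+y\in\lieb\oplus\liem'$ acts as $y$. Expand the $V'$-component of $F(b+y)$ in monomials in $b$. The coefficients are polynomial maps $\liem'\to V'$. They are equivariant under $K_s$, and $B$ acts trivially on both $\liem'$ and $V'$, so they are $K'$-equivariant. Their components of weight zero vanish because $F_0=0$. Proposition~\ref{P:rank1}, applied to each coefficient, solves the $V'$-component of the equation.
\end{proof}

\begin{Remark}
For an indivisible root $\alpha$, the space $G'/K'$ is a sphere exactly if $\alpha$ is spherical. In rank $2$ both possibilities can be seen in the tables of \cite{Kl}. For $\mathrm{SU}(3)$ the submanifold tangent to $\liem_s$ is $(\Sph^3\times\Sph^1)/\Z_2$, and $G'/K'=\R\mathrm P^3$. For a long root of $\mathrm{Sp}(2)$ it is the product $\Sph^3\times\Sph^1$, and $G'/K'=\Sph^3$.
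\end{Remark}

\subsection{The simply connected spaces of type $C_r$}

We now prove Proposition~\ref{P:division} for an irreducible, simply connected space $M$ whose root system is of type $C_r$ with $r\ge2$. Let $\pm\alpha_1,\dots,\pm\alpha_r$ be the long roots, and let $\delta\in R$ be the basic invariant with $\delta|\liea=\prod\alpha_i^2$.

\paragraph{Reduction to odd maps.}
The group $K^*/K\cong\Gamma^*/\Gamma_0$ has order $2$. Let $a=\exp(H_0)$ with $H_0\in\Gamma^*\setminus\Gamma_0$. Then $(\tau F)(x):=aF(\Ad(a)^{-1}x)$ defines an $R$-linear involution of $\cF$ which commutes with $X$, and $(\tau F)_\mu=e^{i\mu(H_0)}F_\mu$. So the even and the odd part of $F$ under $\tau$ both satisfy \eqref{eq:Z}. The even part is $K^*$-equivariant. As $G/K^*$ has no spherical roots, it lies in $X\cF$ by Proposition~\ref{P:walls}.

We may thus suppose that $F$ is odd and homogeneous of degree $d\le2$. By Proposition~\ref{P:walls} and $W$-invariance we may take $q_F=\delta^j$. Assume $j\ge1$. Then
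\[ \delta^jF=X\Phi\;, \]
where $\Phi$ is odd, homogeneous of degree $D:=2rj+d-1$, and not divisible by $\delta$. Oddness gives $\Phi_0=0$. For $\mu\ne0$ we have $\Phi_\mu=\delta^jF_\mu/(i\mu)$, and $F_\mu/\mu$ is a polynomial by \eqref{eq:Z}. Hence $|\Phi|\le C\delta^j$ on bounded subsets of $\liem$.

\paragraph{The values of $\Phi$ on $\{\delta=0\}$.}
Let $\lieb$ and $\liem'$ be as in the proof of Proposition~\ref{P:walls}, for $\alpha=\alpha_1$. For $b\in\lieb$ and $y\in\liem'$ we have $\delta(b+y)=|\alpha_1|^2\langle y,y\rangle\prod_{i\ge2}\alpha_i(b)^2$. So $\Phi(b+y)$ contains only terms of degree $\ge2j$ in $y$.

Now let $(e',z',f')$ be a triple as in (K3) for $\liem'$, and let $x=b+e'$ with $b\in\lieb_\C$ generic. Then $x$ is regular, $\Pi(x)=\Pi(b)$ and $\delta(x)=0$. Because $[z',b]=0$ and $[z',e']=2e'$, equivariance shows that $\Phi(x)$ is a sum of eigenvectors of $z'$ with eigenvalues $\ge4j$. Moreover $x\cdot\Phi(x)=0$, so by the Jordan decomposition both $b$ and $e'$ annihilate $\Phi(x)$. In the $\mathfrak{sl}_2$-module $\ker b$, highest weight vectors of weight $\ge4j$ lie in the image of $e'^{\,4j}$. Hence
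\begin{equation}\label{eq:deep}
\Phi(x)\in\ker x\cap x^{4j}V\;.
\end{equation}
As $\Phi$ is $\bK$-equivariant up to sign, \eqref{eq:deep} holds for every regular $x$ with $\Pi(x)=\Pi(b)$.

By (K1) the map $\Pi$ is flat. Together with (K2) this shows that these $x$ are dense in $\{\delta=0\}$ as $b$ varies. By (K3), $d\delta\ne0$ at regular points. Since $\delta$ does not divide $\Phi$, we can fix a generic $b$ such that $\Phi(x)\ne0$ for the regular $x$ with $\Pi(x)=\Pi(b)$.

\paragraph{A lower bound for the degree.}
The algebra $\tilde\lieg$ is of type $C_r$. Let $\liet$ be the centralizer of $z$ in $\tilde\lieg$, and let $\mathbf N^\pm$ be the unipotent groups belonging to the positive and the negative eigenvalues of $\ad(z)$ on $\tilde\lieg$. The highest root $\beta$ of $(\tilde\lieg,\liet)$ is long and has height $2r-1$, so $\beta(z)=2(2r-1)$. An inner automorphism of $\tilde\lieg$ carries $\liea_\C$ to $\liet$ and $b$ to a generic element $H$ of $\ker\beta$.

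By a theorem of \textsc{Kostant} (\cite{Ko}, Theorem~1.2), $e+H$ is regular in $\tilde\lieg$ and is $\mathbf N^-$-conjugate to a point $x\in S$. By the Jordan decomposition in the Borel subalgebra, $e+H$ is also $\mathbf N^+$-conjugate to $H+y$, where $y$ is a non-zero root vector of $\beta$. So the invariant polynomials of $\tilde\lieg$ take the same values at $x$ and at $b$. An element of $R$ and an invariant of $\tilde\lieg$ with the same restriction to $\liea$ agree on $\tilde\lieg\cap\liem_\C$, because the conjugates of $\liea_\C$ under the connected group of $\tilde\lieg\cap\liek_\C$ are dense there. Hence $\Pi(x)=\Pi(b)$.

By \eqref{eq:deep} we can therefore write $\Phi(x)=n^-n^+v$ with $n^\pm\in\mathbf N^\pm$ and
\[ 0\ne v\in\ker(H+y)\cap(H+y)^{4j}V=\ker y\cap y^{4j}(\ker H)\;. \]
The weights of $\liet$ on $\ker H$ are multiples $c\beta$ of $\beta$. The vector $v$ is a sum of highest weight vectors of weights $\ge4j$ for the $\mathfrak{sl}_2$ of $\beta$, so only $c\ge2j$ occurs in it. Thus all eigenvalues of $z$ occurring in $v$, and hence in $n^+v$, are $\ge4j(2r-1)$. The element $n^-$ does not change the component of largest eigenvalue. So an eigenvalue $\ge4j(2r-1)$ of $z$ occurs in $\Phi(x)$.

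On the other hand, $x_t:=t^2\Ad(t^{-z})x$ is polynomial in $t$, because $x\in S$. Therefore $\Phi(x_t)=t^{2D}\,t^{-z}\Phi(x)$ is polynomial in $t$, and all eigenvalues of $z$ occurring in $\Phi(x)$ are $\le2D$. We obtain $2rj+d-1\ge2j(2r-1)$, that is,
\[ d\ge2j(r-1)+1\ge3\;. \]
This contradicts $d\le2$. Hence $j=0$ and $F\in X\cF$.

\paragraph{End of the proof of Proposition~\ref{P:division}.}
Let $M$ be any space without sphere factor. By Proposition~\ref{P:walls} it remains to show that $q_F(s)\ne0$ for a generic $s\in\ker\alpha$, where $\alpha$ is spherical. We have $M=M^1\times M'$ as in Proposition~\ref{P:spherical}(a), and $M^1$ has rank $\ge2$. Write $\liea=\liea^1\oplus\liea'$. Then $\liem_s\subset\liem^1\oplus\liea'$.

Let $V'$ be the subspace annihilated by $\liea'$. On the sum of the other weight spaces, the elements of $\liem_s$ near $s$ are invertible. On $V'$, the element $x^1+H'\in\liem^1\oplus\liea'$ acts as $x^1$. Expand the $V'$-component of $F(x^1+H')$ in monomials in $H'$. The coefficients are equivariant maps of degree $\le2$ which satisfy \eqref{eq:Z} for $M^1$, so the case just treated applies to them. Thus $x\cdot U(x)=F(x)$ is solvable near $s$ in $\liem_s$, and Proposition~\ref{P:denominator}(b) gives $q_F(s)\ne0$. \hfill$\Box$

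\section{The volume inequality and local rigidity}\label{Se:rigid}

\begin{Theorem}\label{T:ineq}
Let $(M,g_0)$ be a symmetric space of compact type without sphere factor. There is a finite set $\cZ\subset\Gamma\setminus\{0\}$ such that for all $m\ge1$ and $\theta\in(\frac12,1)$ there exist $k\in\mathbb N$ and $\varepsilon,C>0$ with the following property. Let $g$ be a smooth metric with $\|g-g_0\|_{C^k}<\varepsilon$, and put
\[ c:=\left(\frac{\vol(g)}{\vol(g_0)}\right)^{1/n},\qquad D^-:=c-\min_{Z\in\cZ}\frac{\ell_Z^-(g)}{|Z|}\;,\qquad D^+:=\max_{Z\in\cZ}\frac{\ell_Z^+(g)}{|Z|}-c\;. \]
\begin{enumerate}
\item[(a)] We have $D^-\ge0$ and $D^+\ge0$, and there is a diffeomorphism $\varphi$ of $M$ with
\[ \|\varphi^*g-c^2g_0\|_{C^m}\le C\min\{D^-,D^+\}^{\theta}\;. \]
In particular, if $D^-=0$ or $D^+=0$, then $g$ is isometric to $c^2g_0$.
\item[(b)] If $\cC_Z$ persists for $g$ for every $Z\in\cZ$, then $g$ is isometric to a $G$-invariant metric, and hence is symmetric.
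\end{enumerate}
\end{Theorem}

\begin{Remark}
Part (b) makes no assumption on the lengths or on the volume. In rank $1$ its hypothesis says that $g$ is a Zoll metric, so (b) extends the local Zoll rigidity of the projective spaces \cite{Ki} to arbitrary rank.
\end{Remark}

\subsection{The linear estimate}

\begin{Prop}\label{P:estimate}
Suppose that $M$ has no sphere factor. There is a finite set $\cZ\subset\Gamma\setminus\{0\}$ with the following properties.
\begin{enumerate}
\item[(a)] For $m\ge1$ and $\theta\in(0,1)$ there exist $k_1$ and $C$ such that every smooth symmetric 2-tensor $h$ with $\dv h=0$ and $\|h\|_{C^{k_1}}\le1$ satisfies
\[ \|h\|_{C^m}\le C\Bigl(\sum_{Z\in\cZ}\|I_Zh\|_{L^1}\Bigr)^{\theta}. \]
\item[(b)] There are numbers $c_Z>0$ with $\sum_{Z\in\cZ}c_Z\int_GI_Zh=\int_M\tr h$ for all $h$.
\end{enumerate}
\end{Prop}

\begin{proof}
(a) We start with the set $\cZ$ of Theorem~\ref{T:reg}. Let $\mathcal E$ be the space of all $h\in L^2$ with $\dv h=0$ for which all $I_Zh$, $Z\in\cZ$, are smooth. With the seminorms $\|h\|_{L^2}$ and $\|I_Zh\|_{C^j}$ it is a Fr\'echet space. By Theorem~\ref{T:reg}, it coincides as a set with the space of smooth divergence-free tensors. The $C^\infty$-topology is at least as fine, so the two topologies agree by the open mapping theorem. Hence for every $m$ there is $m'$ with
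\begin{equation}\label{eq:Fredholm}
\|h\|_{C^m}\le C\Bigl(\sum_{Z\in\cZ}\|I_Zh\|_{C^{m'}}+\|h\|_{L^2}\Bigr)\qquad(h\in\mathcal E).
\end{equation}

By the Arzel\`a--Ascoli theorem, the common kernel of the $I_Z$, $Z\in\cZ$, in $\mathcal E$ is finite-dimensional. By Proposition~\ref{P:kernel} we can add finitely many vectors to $\cZ$ so that it becomes zero. Then the term $\|h\|_{L^2}$ can be omitted from \eqref{eq:Fredholm}. Otherwise there would be $h_i\in\mathcal E$ with $\|h_i\|_{L^2}=1$ and $I_Zh_i\to0$ in $C^{m'}$ for all $Z\in\cZ$. By \eqref{eq:Fredholm}, a subsequence would converge uniformly to a non-zero element of the kernel.

For large $k_1$, the interpolation inequality $\|u\|_{C^{m'}}\le C\|u\|_{L^1}^\theta\|u\|_{C^{k_1}}^{1-\theta}$ holds on $G$. We apply it to $u=I_Zh$ and obtain (a).

(b) Let $\tr_i$ be the trace over the parallel subbundle of $TM$ defined by $\liem^i$. The $K_0$-invariant symmetric bilinear forms on $\liem$ are the linear combinations of the inner products of the factors. Hence, for a suitably normalized Haar measure,
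\[ \int_GI_Zh=\sum_i\frac{|Z^i|^2}{\dim\liem^i}\int_M\tr_ih\;, \]
where $Z^i$ is the $\liea^i$-component of $Z$. We add to $\cZ$ one non-zero vector of $\Gamma\cap\liea^i$ for each $i$, which does not affect (a). We give small positive weights to all the other elements of $\cZ$. The equations $\sum_Zc_Z|Z^i|^2=\dim\liem^i$ then determine positive weights for the added vectors.
\end{proof}

\subsection{Proof of Theorem~\ref{T:ineq}}

We take $\cZ$ and $k_1\ge\max\{m,3\}$ from Proposition~\ref{P:estimate}. We use the slice theorem in the following standard form (\cite{Eb}; compare \cite{CDS}, Theorem~2.1). For large $k$, every smooth metric $g$ which is $C^k$-close to $g_0$ admits a smooth diffeomorphism $\varphi$ with $\dv(\varphi^*g)=0$. Moreover $\varphi\to\mathrm{id}$ and $\varphi^*g\to g_0$ in $C^{k_1}$ as $g\to g_0$ in $C^k$. (One applies the implicit function theorem in H\"older spaces to $Y\mapsto\dv((\exp Y)^*g)$, on the vector fields $Y$ which are orthogonal to the Killing fields. The linearization is elliptic and invertible there, and the solution is smooth by elliptic regularity.)

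(a) By scaling we may suppose $c=1$. We replace $g$ by $\varphi^*g=g_0+h$, which does not change $D^\pm$. The equality of the volumes gives $\int_M\tr h=O(\|h\|_{C^0}^2)$. Put
\[ A:=\max\{D^-,0\}+\|h\|_{C^1}^2\;. \]
For $Z\in\cZ$ we have $e_g\ge|Z|^2(1-D^-)^2\ge|Z|^2(1-2D^-)$ on $\cC_Z$. By \eqref{eq:expansion} with $g_1=g_0$, there is a constant $C_1$ such that
\[ I_Zh+C_1A\ge0\quad\text{on }G\text{, for all }Z\in\cZ\;. \]
By Proposition~\ref{P:estimate}(b), the sum of the integrals of these non-negative functions, taken with the positive weights $c_Z$, is $O(A)$. Hence $\|I_Zh\|_{L^1}=O(A)$ for each $Z\in\cZ$. Proposition~\ref{P:estimate}(a) now yields
\[ \|h\|_{C^m}\le C\max\{D^-,0\}^\theta+C\|h\|_{C^1}^{2\theta}\;. \]
Since $2\theta>1$, the last term is at most $\frac12\|h\|_{C^m}$ when $\varepsilon$ is small. Thus $\|h\|_{C^m}\le2C\max\{D^-,0\}^\theta$. If $D^-\le0$, this forces $h=0$, and then $D^-=0$. This proves the assertions about $D^-$.

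For $D^+$ we define $A$ with $D^+$ in place of $D^-$. From $e_g\le|Z|^2(1+D^+)^2$ we get $C_1A-I_Zh\ge0$, and the rest of the argument is the same.

(b) Again we may suppose $\dv g=0$. Let $g_1$ be the average of $g$ over $G$, and put $h:=g-g_1$. The metric $g_1$ is invariant and close to $g_0$. It is parallel, so $\dv h=0$. The average of $h$ over $G$ vanishes, so $\int_GI_Zh=0$.

By hypothesis, $e_g$ is constant on $\cC_Z$ for $Z\in\cZ$. By \eqref{eq:expansion}, $I_Zh$ is therefore constant up to an error $O(\|h\|_{C^1}^2)$. As its mean is zero, $\|I_Zh\|_{C^0}=O(\|h\|_{C^1}^2)$. Proposition~\ref{P:estimate}(a) gives $\|h\|_{C^1}\le C\|h\|_{C^1}^{2\theta}$, and so $h=0$ when $\varepsilon$ is small. \hfill$\Box$

\subsection{Proof of Theorem~\ref{T:main}}

(a)$\Rightarrow$(b). We apply Theorem~\ref{T:ineq} with $m=1$ and $\theta=\frac34$, and put $L:=1+\max_{Z\in\cZ}|Z|$. The numbers $\ell_Z^\pm(g)$ belong to $\cL(g)$, and by \eqref{eq:expansion} they tend to $|Z|$ as $g\to g_0$. Because $\cL(g_0)$ is discrete, for small $\varepsilon$ the hypothesis forces $\ell_Z^\pm(g)=|Z|$ for all $Z\in\cZ$. Then $D^-=c-1$ and $D^+=1-c$. Both are non-negative, so $c=1$ and $D^\pm=0$. Hence $g$ is isometric to $g_0$.

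(b)$\Rightarrow$(c) is obvious.

(c)$\Rightarrow$(a). Suppose $M=\Sph^p\times M'$ with $p\ge2$, scaled so that the sphere has radius $1$. Let $u\ne0$ be a small, smooth, odd function on $[-1,1]$ which vanishes near $\pm1$. All geodesics of the metric
\[ (1+u(\cos\rho))^2\,d\rho^2+\sin^2\!\rho\;g_{\Sph^{p-1}} \]
on $\Sph^p$ are closed, with least period $2\pi$ (\cite{Be}, Chapter~4), and this metric is not locally symmetric. Its product with $M'$ has the same set of lengths as $g_0$, is not isometric to $g_0$, and tends to $g_0$ in $C^\infty$ as $u\to0$. So (c) fails. \hfill$\Box$

\begin{Remark}
A homeomorphism of unit tangent bundles which conjugates two geodesic flows, preserving time, preserves the periods. So if $M$ has no sphere factor, every metric near $g_0$ whose geodesic flow is conjugate to that of $g_0$ is isometric to $g_0$. The conjugacy need not be differentiable or close to the identity.
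\end{Remark}

\section{Summary}\label{Se:summary}

The following table records, for the symmetric spaces of compact type, whether finitely many lengths of closed geodesics determine the metric locally.

\begin{center}
\begin{tabular}{|p{7.8cm}|c|l|}
\hline
$M$ & determined & reference \\
\hline
$\Sph^p$ and $\Sph^p\times M'$, $p\ge2$ & no & Zoll metrics \cite{Be} \\
\hline
projective spaces which are not spheres & yes & \cite{Ki}, Theorem~\ref{T:main} \\
\hline
all irreducible spaces of rank $\ge2$, including the compact simple Lie groups of rank $\ge2$ & yes & Theorem~\ref{T:main} \\
\hline
all reducible spaces without sphere factor, for example $\mathrm{SO}(4)$ and $\C\mathrm P^2\times\C\mathrm P^2$ & yes & Theorem~\ref{T:main} \\
\hline
\end{tabular}
\end{center}

In all the affirmative cases, the sharp inequality \eqref{eq:intro} holds together with its stability estimate. The results are local in the space of metrics. The proof gives no explicit value for the bound $L$ or for the order $k$, and it does not cover spaces with a Euclidean factor.

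\end{document}
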